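\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{Main}{Theorem}\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{PProp}{Proposition}\renewcommand{\thePProp}{\Alph{PProp}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{question}{Question}
\newtheorem{observation}{Observation}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\fh}{\mathfrak h}\newcommand{\fn}{\mathfrak n}\newcommand{\fa}{\mathfrak a}
\newcommand{\cH}{\mathcal H}\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}

\title[Local rigidity for irreducible lattices]{Local rigidity for affine actions of irreducible lattices without property (T)}
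\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a product of at least two noncompact simple Lie groups, such as $\SL_2(\Z[\sqrt2])$. We prove that the following actions of $\Gamma$ are $C^\infty$ locally rigid:
\begin{itemize}
\item[$(i)$] every affine action on a compact nilmanifold;
\item[$(ii)$] every action by translations on a compact irreducible quotient of a semisimple group in which at least two of the simple factors take part.
\end{itemize}
We assume neither property (T), nor cocompactness of $\Gamma$, nor hyperbolicity of the action.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction, statements and overview of the main proofs}

\subsection{Background and context}

An action of a finitely generated group on a compact manifold is \emph{locally rigid} if all nearby smooth actions are smoothly conjugate to it. The main examples are algebraic. Let $H$ be a connected Lie group, $\Lambda$ a cocompact lattice in $H$, and $M=H/\Lambda$. A diffeomorphism of $M$ is \emph{affine} if it has the form $x\Lambda\mapsto h_0\vartheta(x)\Lambda$, where $h_0\in H$ and $\vartheta$ is an automorphism of $H$ with $\vartheta(\Lambda)=\Lambda$.

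The study of affine actions of higher rank lattices began with Anosov actions, in the work of Hurder \cite{Hu}, Katok, Lewis and Zimmer \cite{KLZ}, and Katok and Spatzier \cite{KS2}. Margulis and Qian \cite{MQ} treated weakly hyperbolic actions. Fisher and Margulis \cite{FM} then removed all hyperbolicity assumptions. They proved that, for real algebraic $H$, affine actions of a lattice $\Gamma<G$ are locally rigid as soon as \emph{every} simple factor of $G$ has real rank at least two. Their proof relies on property (T), in particular along the directions which the group neither expands nor contracts.

This leaves out many higher rank lattices, beginning with the Hilbert modular groups. An irreducible lattice in $\SL_2(\R)\times\SL_2(\R)$ satisfies Margulis superrigidity but does not have property (T). The survey \cite[\S 6]{Fi1} discusses the problem of extending local rigidity beyond the setting of \cite{FM}. We are concerned with the following form of it.

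\begin{question}\label{q}
Let $\Gamma$ be an irreducible lattice in a product of simple Lie groups, some of which have rank one. Which affine actions of $\Gamma$ are locally rigid?
\end{question}

The results known to us lie at the two ends of the dynamical spectrum. Fisher \cite{Fi2} proved local rigidity for certain isometric actions of such lattices. Lee \cite{Le} proved a dynamical cocycle superrigidity theorem without property (T), and deduced local rigidity for actions with enough hyperbolicity. There are also local rigidity theorems for partially hyperbolic actions of higher rank \emph{abelian} groups \cite{KS2,DK,Wa}, which can be applied to subgroups of $\Gamma$. We know of no earlier general result for actions of $\Gamma$ that have both hyperbolic and neutral directions.

In this paper we answer Question \ref{q} completely for nilmanifolds. For translations on irreducible quotients of semisimple groups we prove local rigidity under a condition that cannot be dropped. The method comes from the work of Damjanovi\'c, Fayad and Saprykina \cite{DFS} on parabolic $\Z^2$-actions, as we explain in \S\ref{s:overview}.

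\subsection{Main results and representative examples}

Throughout the paper
$$G=G_1\times\dots\times G_n,\qquad n\ge2,$$
where each $G_i$ is the noncompact group of real points of a simply connected $\R$-almost simple algebraic group, and $\Gamma$ is an irreducible lattice in $G$. Lattices in other linear groups locally isomorphic to $G$ are covered by passing to a finite central extension. The group $\Gamma$ is finitely presented, and we fix a finite symmetric generating set $S$.

\begin{definition}
A $C^\infty$ action of $\Gamma$ on $M$ is \emph{locally rigid} if for all $q\in\mathbb N$ and $\varepsilon>0$ there are $\ell\in\mathbb N$ and $\delta>0$ with the following property. Any $C^\infty$ action whose generators are $\delta$-close to the given ones in $C^\ell$ is conjugate to the given action by a $C^\infty$ diffeomorphism that is $\varepsilon$-close to the identity in $C^q$.
\end{definition}

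We use two theorems of Margulis \cite{Ma}. The \emph{normal subgroup theorem} says that a normal subgroup of $\Gamma$ is finite or of finite index. In particular, finite index subgroups of $\Gamma$ have finite abelianization. The \emph{superrigidity theorem}, in the form of \cite[Theorem 16.1.4]{WM}, gives the decomposition \eqref{e:super} below on a subgroup of finite index.

\begin{lemma}\label{l:super}
Let $\sigma:\Gamma\to\GL(V)$ be a finite-dimensional real representation.
\begin{enumerate}
\item There are a continuous representation $\sigma_G$ of $G$ and a bounded representation $\kappa$ of $\Gamma$, commuting with $\sigma_G(G)$, such that
\begin{equation}\label{e:super}
\sigma(\gamma)=\sigma_G(\gamma)\kappa(\gamma),\qquad\gamma\in\Gamma .
\end{equation}
Any algebraic group containing $\sigma(\Gamma)$ contains $\sigma_G(G)$ and $\kappa(\Gamma)$.
\item $H^1(\Gamma,V)=0$.
\item If $\sigma(\Gamma)$ is discrete and $\sigma_G$ is trivial on some $G_i$, then $\sigma(\Gamma)$ is finite.
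\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let \eqref{e:super} hold on a normal subgroup $\Gamma'$ of finite index. For $\gamma\in\Gamma'$, the hyperbolic part in the Jordan decomposition of $\sigma(\gamma)$ is $\sigma_G(\gamma_h)$, where $\gamma_h$ is the hyperbolic part of $\gamma$. By the Borel density theorem the vectors $\log\gamma_h$ span the Lie algebra of $G$. So $\sigma_G(G)$ lies in any algebraic group containing $\sigma(\Gamma)$, and $\sigma(\gamma)\sigma_G(g)\sigma(\gamma)^{-1}=\sigma_G(\gamma g\gamma^{-1})$ for all $\gamma\in\Gamma$ and $g\in G$. Thus $\kappa=\sigma_G^{-1}\sigma$ has the stated properties on all of $\Gamma$.

(2) By (1), a $\Gamma$-invariant subspace is invariant under $\sigma_G(G)$ and under the compact closure of $\kappa(\Gamma)$, so it has an invariant complement. This applies to every representation, and in particular to extensions of $\R$ by $V$.

(3) Let $O$ be a compact symmetric neighborhood of the identity in the product of the other factors. As $G_i\times O$ has infinite volume, the set $\Gamma\cap(G_i\times O^2)$ is infinite. On it $\sigma$ is bounded, so it takes finitely many values. Hence $\ker\sigma$ is infinite, and so has finite index.
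\end{proof}

Let $\Gamma$ act on $M=H/\Lambda$ by affine maps, and let $\fh$ be the Lie algebra of $H$. The \emph{linear part} $\sigma:\Gamma\to\Aut(\fh)$ is defined by the identity $\gamma\circ\exp(Z)\circ\gamma^{-1}=\exp(\sigma(\gamma)Z)$ between maps of $M$. From now on $\sigma_G$ and $\kappa$ refer to this representation, and $K\subset\Aut(\fh)$ is the closure of $\kappa(\Gamma)$.

The theorem of Fisher and Margulis does not extend word for word.

\begin{example}[Actions through one factor]\label{ex:flex}
Let $G=\SL_2(\R)^2$, and let $\Gamma$ act on $\SL_2(\R)/\Lambda$ through its first projection. Deform $\Lambda$ to nonconjugate lattices $\Lambda_t$. The quotients are diffeomorphic, so we get a smooth family of actions on one manifold. The projection of $\Gamma$ is dense. A conjugacy between two of these actions is therefore $\SL_2(\R)$-equivariant, and forces the lattices to be conjugate. The action is not locally rigid.
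\end{example}

Our main results are the following.

\begin{Main}\label{t:A}
Every affine action of $\Gamma$ on a compact nilmanifold is locally rigid.
\end{Main}

\begin{Main}\label{t:B}
Let $H$ be a connected semisimple Lie group with finite center and no compact factors, and let $\Lambda$ be an irreducible cocompact lattice in $H$. Let $\Gamma$ act on $H/\Lambda$ by left translations through a homomorphism $\theta:\Gamma\to H$. If $\sigma_G$ is nontrivial on at least two simple factors of $G$, then the action is locally rigid. This is the case whenever $\theta(\Gamma)$ is infinite and discrete.
\end{Main}

The last sentence follows from Lemma \ref{l:super}(3).

\begin{example}
Let $\Gamma=\SL_2(\Z[\sqrt2])$. The block diagonal embedding of $\SL_2(\R)^2$ makes $\Gamma$ act on any compact quotient of $\SL_4(\R)$. The group $\Gamma$ also preserves an integral symplectic form on $\Z[\sqrt2]^2$, so it acts on a Heisenberg nilmanifold of dimension five. Both actions are locally rigid. Both preserve a nowhere vanishing vector field, which spans a direction neutral for the whole group.
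\end{example}

\begin{observation}[What is not settled here]
We do not answer Question \ref{q} for all $H$. Theorem \ref{t:C} below holds for arbitrary $H$, but we check its hypothesis only in the two cases above. For translations we say nothing when $\sigma_G$ is trivial, or is nontrivial on a single factor. Example \ref{ex:flex} shows that local rigidity can fail in the latter case.
\end{observation}

\subsection{Affine actions with the gap property}

Normalize the Haar measure of $G$ so that $\Gamma\backslash G$ has volume one. For a unitary representation $\tau$ of $\Gamma$ on a Hilbert space $\cH$, let $\Ind\tau$ be the space of measurable maps $f:G\to\cH$ with $f(\gamma g)=\tau(\gamma)f(g)$ and $\|f(\cdot)\|\in L^2(\Gamma\backslash G)$. The group $G$ acts on it by right translations.

Affine maps preserve the Haar probability measure of $M$. We write $\pi$ and $U$ for the unitary representations of $\Gamma$ and of $H$ on $L^2(M)$.

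\begin{definition}\label{d:gap}
An affine action has the \emph{gap property} if there are a closed subspace $E\subset L^2(M)$, invariant under $H$ and $\Gamma$, and two distinct simple factors of $G$, such that:
\begin{enumerate}
\item $\Gamma$ acts on $E$ through a finite group;
\item for every finite-dimensional unitary representation $\eta$ of $\Gamma$, neither of the two factors has almost invariant vectors in $\Ind(\pi|_{E^\perp}\otimes\eta)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{p:gap}
The actions in Theorems \ref{t:A} and \ref{t:B} have the gap property.
\end{proposition}

The proof uses two known results.

\begin{itemize}
\item[(G1)] \emph{Strong spectral gap} (see \cite{KeS} and the references in its introduction). For $H$ and $\Lambda$ as in Theorem \ref{t:B}, there is $p<\infty$ such that a dense set of vectors in $L^2_0(H/\Lambda)$ have matrix coefficients in $L^p(H)$. Consequently some tensor power of $L^2_0(H/\Lambda)$ embeds in a multiple of $L^2(H)$.
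\item[(G2)] \emph{Relative property (T).} Let $G_i$ act by automorphisms on a simply connected nilpotent Lie group $F$, with no nonzero fixed vector in $F/[F,F]$. Then every unitary representation of $G_i\ltimes F$ with almost invariant vectors has a nonzero $F$-fixed vector. For abelian $F$ this is classical (see \cite[\S1.4]{BHV} and \cite{Co}), and \cite{CMS} reduces the general case to the abelian one.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{p:gap}]
{\sc Case 1: translations.} Let $E$ be the space of constants, and let $\sigma_G$ be nontrivial on $G_i$. Suppose that $G_i$ has almost invariant unit vectors $f_j$ in $\Ind(\pi|_{E^\perp}\otimes\eta)$. Let $k$ be the tensor power in (G1). The map $v\mapsto v^{\otimes k}/\|v\|^{k-1}$ is Lipschitz, equivariant and norm preserving. Applying it pointwise to $f_j$, we obtain almost invariant unit vectors $F_j$ in $\Ind L^2(H;\cH)$. Here $\Gamma$ acts by left translations on $H$ and unitarily on a Hilbert space $\cH$.

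The functions $\|F_j(g)(x)\|^2$ are probability densities on $\Gamma\backslash(G\times H)$, almost invariant in $L^1$ under right translation of $g$ by $G_i$. By \eqref{e:super}, the map
$$(g,x)\longmapsto K\,\sigma_G(g)^{-1}\Ad(x)\in K\backslash\Aut(\fh)$$
is $\Gamma$-invariant, and it is $G_i$-equivariant. Pushing forward, we get probability measures on $K\backslash\Aut(\fh)$ that are almost $G_i$-invariant in total variation. The action of $G_i$ on this space is proper, so $G_i$ is amenable by Reiter's criterion. This is a contradiction.

\smallskip
{\sc Case 2: nilmanifolds.} Let $H=N$ be simply connected and nilpotent, with Lie algebra $\fn$, and fix $i$. Write $\fn=W\oplus\fn^{G_i}$, where $W$ is the sum of the nontrivial irreducible $G_i$-submodules. The space $W$ is invariant under $\sigma_G(G)$ and $K$, and $[\fn^{G_i},W]\subset W$. So $W$ generates the Lie algebra of a connected normal subgroup $N_i$, which is invariant under $\sigma_G(G)$ and $K$. Let $E_i\subset L^2(M)$ be the space of $N_i$-fixed vectors. It is invariant under $N$ and $\Gamma$.

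We claim that $\Gamma$ acts on $E_i$ through a finite group. Let $\Lambda'$ be the closure of $N_i\Lambda$. Its identity component $N'$ is normalized by $\Lambda$, hence by $N$. So $M'=N/\Lambda'$ is a nilmanifold, $E_i=L^2(M')$, and $\Gamma$ acts affinely on $M'$. On the abelianization of $N/N'$ the linear part preserves a lattice, and $G_i$ acts trivially. By Lemma \ref{l:super}(3), a finite index subgroup of $\Gamma$ acts trivially on this abelianization. Its image in the affine group of $M'$ is then nilpotent, finitely generated and of finite abelianization. It is therefore finite, which proves the claim.

Next let $\tau=\pi|_{E_i^\perp}\otimes\eta$. Embed $\Gamma$ as a lattice in $G\times K$ by $\gamma\mapsto(\gamma,\kappa(\gamma))$, and let $\rho$ be the representation of $G\times K$ induced from $\tau$. It contains $\Ind\tau$ as the space of maps that do not depend on the second variable. For $x\in N_i$ put
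$$(\rho(x)f)(g,k)=U(\sigma_G(g)k\cdot x)\,f(g,k).$$
Since $\pi(\gamma)U(x)\pi(\gamma)^{-1}=U(\sigma(\gamma)x)$, this is well defined, and it extends $\rho|_{G_i}$ to $G_i\ltimes N_i$. There is no nonzero $N_i$-fixed vector, because $E_i^\perp$ has none.

Let $F$ be the free nilpotent Lie group on $W$ of the same step as $N$. It maps onto $N_i$ equivariantly, and it has dilations $\delta_t$ that commute with $G_i$. Let $\rho_t$ be the representation of $G_i\ltimes F$ obtained from $\rho$ by composing with $\delta_t$. Suppose that $G_i$ has almost invariant vectors $f_j$ in $\rho$. If $t_j\to0$ fast enough, the vectors $f_j$, placed in the summands of $\bigoplus_j\rho_{t_j}$, are almost invariant under $G_i\ltimes F$. By (G2) some $\rho_{t_j}$ has a nonzero $F$-fixed vector, a contradiction.

The closure $E$ of $E_1+E_2$ now satisfies Definition \ref{d:gap} with the factors $G_1$ and $G_2$.
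\end{proof}

\subsection{Local rigidity}

By Proposition \ref{p:gap}, Theorems \ref{t:A} and \ref{t:B} are consequences of the next statement.

\begin{Main}\label{t:C}
Let $H$ be any connected Lie group and $\Lambda$ a cocompact lattice in $H$. Every affine action of $\Gamma$ on $M=H/\Lambda$ with the gap property is locally rigid. Moreover $H^1(\Gamma,\mathrm{Vect}^\infty(M))=0$.
\end{Main}

From now on we fix such an action, and number the factors so that those in Definition \ref{d:gap} are $G_1$ and $G_2$.

\subsection{Overview of the proof of Theorem \ref{t:C}}\label{s:overview}

We use a KAM scheme, as Damjanovi\'c and Katok \cite{DK} did for abelian actions. At each step the perturbation is a cocycle up to a quadratic error, and we must write it as a coboundary up to a quadratic error. The criterion of \cite{Fi2} asks for a tame splitting of the whole cochain complex for this purpose.

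The key idea, which we take from \cite{DFS}, is that the two unknowns play different roles. The conjugacy must be controlled in all norms. The error has to be quadratic only in the lowest norm, and the authors of \cite{DFS} remark that $L^2$ would do. They use this to absorb a loss of derivatives caused by parabolic orbits. Here it lets us estimate the error by Hilbert space arguments, which say nothing about its derivatives. Two tasks remain.

\begin{itemize}
\item[$(i)$] \emph{Solve the linearized equation in $L^2$.} In \cite{DFS} one generator defines a solution, by summation in a good direction along its dual orbits, and the second generator removes the obstruction. We give these roles to one simple factor of $G$ and to the product of the others. For unitary coefficients this argument is due to Shalom \cite{Sh}. The contraction that we use for the other coefficients is in the spirit of \cite{Ma,MQ}. Related $L^2$ vanishing theorems for cocompact lattices are in \cite{Zi,FH}.

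\item[$(ii)$] \emph{Show that this solution has little mass at high frequencies.} For each weight space of $\fh$ and each component of the solution, we average along a direction of $G$ that preserves the frequency in that weight space and does not expand that component. Such a direction exists because the rank is at least two. Ellipticity then combines the weight spaces. Proving regularity one weight space at a time, with the help of singular directions, goes back to Katok and Spatzier \cite{KS1}; see also \cite{Wa} for its use in KAM schemes. Our averages involve only finitely many elements of $\Gamma$, so the cusps of $\Gamma\backslash G$ cause no difficulty at this stage.
\end{itemize}

\subsection{Plan of the paper}

In \S\ref{s:iter} we state the linear estimate, Proposition \ref{P:main}, and deduce local rigidity from it. Section \ref{s:aver} carries out tasks $(i)$ and $(ii)$. In \S\ref{s:lin} we combine them to prove Proposition \ref{P:main} and the last assertion of Theorem \ref{t:C}.

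\section{Proof of Theorem \ref{t:C}: the iteration part}\label{s:iter}

\subsection{Linearization of the problem and the main iterative step: Proposition \ref{P:main}}

The action of $H$ identifies vector fields on $M$ with maps $Y:M\to\fh$. The group $\Gamma$ acts on them by
$$\gamma Y=\sigma(\gamma)\,Y\circ\gamma^{-1},$$
that is, by $\pi\otimes\sigma$. We write $\|\cdot\|_r$ for the $C^r$ norm and $|\cdot|$ for the $L^2$ norm, both for vector fields and for finite families of them. Constants may depend on the unperturbed action and on the indicated subscripts.

Fix a finite set $R$ of defining relations for $\Gamma$, written as positive words in $S$ and including the words $ss^{-1}$. A \emph{cochain} is a family $c=(c_s)_{s\in S}$ of vector fields. Put
$$(d^0h)_s=sh-h,\qquad (d^1c)_w=\sum_{j=1}^l s_1\cdots s_{j-1}\,c_{s_j}\quad\text{for }w=s_1\cdots s_l\in R.$$
Then $d^1d^0=0$, and $\ker d^1$ is the space of cocycles of $\Gamma$.

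Let $D=\dim M+1$. Let $S_N$ be the spectral projection of a fixed Laplacian on $M$ onto the eigenvalues at most $N^2$. By the Sobolev embedding, for $N\ge1$,
\begin{equation}\label{e:trunc}
\|S_Nu\|_r\le C_rN^{r+D-1}|u|,\qquad \|u\|_1\le C_r\big(N^D|u|+N^{D-r}\|u\|_r\big),
\end{equation}
the second inequality being valid for $r\ge D$.

\begin{PProp}\label{P:main}
For every smooth cochain $c$ and every $N\ge1$ there is a smooth vector field $h$ such that
\begin{align}
\|h\|_r&\le C_rN^{r+D-1}|c| &&\text{for all }r\ge0,\label{e:h}\\
|c-d^0h|&\le C_r\big(|d^1c|+N^{-r}\|c\|_r\big)&&\text{for all even }r\ge2.\label{e:err}
\end{align}
\end{PProp}

\subsection{Iteration set-up}

For a $C^1$-small vector field $Y$, let $e(Y)$ be the diffeomorphism $x\mapsto\exp(Y(x))x$. Every diffeomorphism $C^1$-close to the identity has this form, and $\gamma\, e(Y)\gamma^{-1}=e(\gamma Y)$. Define $Y\star Y'$ and $Y^-$ by $e(Y)\circ e(Y')=e(Y\star Y')$ and $e(Y)^{-1}=e(Y^-)$. The standard estimates for compositions and inverses \cite[\S II.2]{Ha} give, for $C^1$-small $Y$ and $Y'$,
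\begin{equation}\label{e:comp}
\begin{aligned}
\|Y\star Y'-Y-Y'\|_0+\|Y^-+Y\|_0&\le C(\|Y\|_1+\|Y'\|_1)^2,\\
\|Y\star Y'\|_r+\|Y^-\|_r&\le C_r(\|Y\|_r+\|Y'\|_r).
\end{aligned}
\end{equation}
Write the generators of a perturbed action as $e(c_s)\circ s$. We call $c$ the cochain of the perturbation.

\begin{lemma}\label{l:step}
There is $\varepsilon_0>0$ with the following property. Let $c$ be the cochain of a perturbation, with $\|c\|_1+N^D|c|\le\varepsilon_0$, and let $h$ be given by Proposition \ref{P:main}. Let $c'$ be the cochain of the action conjugated by $e(h)$. Then
\begin{align}
|c'|&\le C_r\Big(\big(N^D|c|+N^{D-r}\|c\|_r\big)^2+N^{-r}\|c\|_r\Big)&&\text{for even }r\ge D,\label{e:low}\\
\|c'\|_r&\le C_r\big(\|c\|_r+N^{r+D}|c|\big)&&\text{for all }r\ge1.\label{e:high}
\end{align}
\end{lemma}

\begin{proof}
The perturbed generators satisfy each relation $s_1\cdots s_l\in R$. This reads
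$$c_{s_1}\star(s_1c_{s_2})\star\dots\star(s_1\cdots s_{l-1}c_{s_l})=0 .$$
By \eqref{e:comp}, $\|d^1c\|_0\le C\|c\|_1^2$. Next, $c'_s=h\star c_s\star(sh^-)$. So \eqref{e:comp} and \eqref{e:h} give \eqref{e:high}, and also
$$\|c'-(c-d^0h)\|_0\le C(\|c\|_1+N^D|c|)^2 .$$
Together with \eqref{e:err} and \eqref{e:trunc}, this proves \eqref{e:low}.
\end{proof}

\subsection{Convergence of the iterative scheme}

Given $q$, put $p=4D+q+2$ and $\ell=6p$. Let $N_0$ be large and $N_{j+1}=N_j^{3/2}$. Assume that the initial cochain $c_0$ is so small in $C^\ell$ that
\begin{equation}\label{e:ind}
|c_j|\le N_j^{-p},\qquad\|c_j\|_\ell\le N_j^{2\ell/3}
\end{equation}
holds for $j=0$. Suppose that \eqref{e:ind} holds for some $j$. Then
$$N_j^D|c_j|+N_j^{D-\ell}\|c_j\|_\ell\le2N_j^{D-p}.$$
By \eqref{e:trunc}, Lemma \ref{l:step} applies with $N=N_j$. It produces $h_j$ and $c_{j+1}$ with
\begin{align*}
|c_{j+1}|&\le C\big(N_j^{2D-2p}+N_j^{-2p}\big)\le N_j^{-3p/2}=N_{j+1}^{-p},\\
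\|c_{j+1}\|_\ell&\le C\big(N_j^{2\ell/3}+N_j^{\ell+D-p}\big)\le N_j^{\ell}=N_{j+1}^{2\ell/3},
\end{align*}
provided $N_0$ is large enough. Hence \eqref{e:ind} holds for all $j$.

Now fix any $r\ge1$. By \eqref{e:high}, $\|c_{j+1}\|_r\le C_r(\|c_j\|_r+N_j^{r-1})$. An induction starting from a large $j$ gives $\|c_j\|_r=O(N_j^{2r/3})$. We insert this in \eqref{e:low} with $r$ large and find, for every $L$,
$$|c_{j+1}|=O\big(N_j^{2D}|c_j|^2+N_j^{-L}\big).$$
If $|c_j|=O(N_j^{-P})$ with $P\ge p$, it follows that $|c_j|=O(N_j^{-P'})$ with $P'=\frac43(P-D)\ge P+\frac23$. So $|c_j|$ decays faster than any power of $N_j$.

By \eqref{e:h}, $\sum_j\|h_j\|_r<\infty$ for every $r$, and $\sum_j\|h_j\|_{q+1}\le CN_0^{-1}$. Therefore $e(h_j)\circ\dots\circ e(h_0)$ converges in $C^\infty$ to a diffeomorphism, whose $C^q$ distance to the identity tends to zero as $N_0\to\infty$. Since $\|c_j\|_1\to0$, it conjugates the perturbed action to the affine one. This proves local rigidity, assuming Proposition \ref{P:main}.

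\section{Estimates of averages along the orbits of $G$}\label{s:aver}

This section contains the two main steps. Proposition \ref{P:van} is a vanishing theorem with Hilbert space coefficients. Proposition \ref{P:reg} bounds the high frequencies of a vector field $h$ by those of $d^0h$. All spaces are complexified.

\subsection{Notations}\label{s:not}

\begin{itemize}
\item $d(g)$ is the distance from $g$ to the identity for a left-invariant Riemannian metric on $G$, and $\operatorname{len}(\gamma)$ is the word length in $\Gamma$. By \cite{LMR}, $\operatorname{len}(\gamma)\le C(1+d(\gamma))$. There is a measurable fundamental domain $\cF\subset G$ for $\Gamma\backslash G$ with $\int_\cF d(g)^2\,dg<\infty$; see \cite[\S2]{Sh}.

\item $\fa=\fa_1\oplus\dots\oplus\fa_n$ is a maximal split abelian subalgebra of the Lie algebra of $G$. Let $\fh=\bigoplus_\alpha\fh_\alpha$ be the weight decomposition of $\sigma_G$, with projections $p_\alpha$. The weight $0$ is allowed. Each $\fh_\alpha$ is $K$-invariant, and we fix a $K$-invariant inner product for which these spaces are orthogonal.

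\item $H^r$ is the Sobolev space on $M$, with the norm defined by products of at most $r$ vector fields from a basis of $\fh$. These vector fields are skew-symmetric on $L^2(M)$. Since $E$ is $H$-invariant, they commute with the projections onto $E$ and $E^\perp$.

\item For an orthonormal basis $(Z_j)$ of $\fh_\alpha$ and $g\in G$, put
$$L_{\alpha,g}=-\sum_j(\sigma_G(g)Z_j)^2 .$$
This does not depend on the basis. By \eqref{e:super},
\begin{equation}\label{e:L}
\pi(\gamma)L_{\alpha,g}\pi(\gamma)^{-1}=L_{\alpha,\gamma g},\qquad L_{\alpha,g\exp B}=L_{\alpha,g}\quad\text{if }B\in\fa,\ \alpha(B)=0 .
\end{equation}

\item For an integer $m\ge1$, a real $\lambda\ge1$ and a scalar or vector valued $u\in L^2$, put
\begin{align*}
\omega(u)&=\inf\big\{|u_0|+\lambda^{-2m}\|u_1\|_{H^{2m}}\big\},\\
\omega_{\alpha,g}(u)&=\inf\big\{|u_0|+\lambda^{-2m}|L_{\alpha,g}^mu_1|\big\}.
\end{align*}
Both infima are over the decompositions $u=u_0+u_1$ with $u_1\in H^{2m}$. These seminorms measure the mass of $u$ at frequencies above $\lambda$, in all directions and in the directions $\sigma_G(g)\fh_\alpha$ respectively. In particular
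\begin{equation}\label{e:tail}
|u-S_\lambda u|\le C_m\,\omega(u).
\end{equation}
Constants never depend on $\lambda$.
\end{itemize}

We also use two theorems of Mautner and Moore (see \cite[Chapter 11]{WM}). Let $0\ne B\in\fa$. In a unitary representation of $G$, a vector fixed by all $\exp(tB)$ is fixed by each $G_i$ on which $B$ has a nonzero component. As $\Gamma$ is irreducible, the flow $\exp(tB)$ is ergodic on $\Gamma\backslash G$.

\subsection{The higher rank trick for two commuting factors}

\begin{PProp}\label{P:van}
Let $\tau$ be a unitary representation of $\Gamma$ on $\cH$ such that neither $G_1$ nor $G_2$ has almost invariant vectors in $\Ind\tau$. Then $H^1(\Gamma,\cH\otimes V)=0$ for every finite-dimensional complex $G$-module $V$.
\end{PProp}

\begin{proof}
We may assume that $V=V_1\otimes\dots\otimes V_n$ is irreducible. A cocycle $c$ takes values in a separable invariant subspace, so we may assume that $\cH$ is separable. We must find a fixed point for the affine action $\gamma*v=\gamma v+c(\gamma)$.

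Call a measurable map $f:G\to\cH\otimes V$ a \emph{section} if $f(\gamma g)=\gamma*f(g)$. The group $G$ acts on sections by $(af)(g)=f(ga)$. A $G$-invariant section is almost everywhere constant, and its value is a fixed point. If $u$ is the difference of two sections, we put $[u](g)=\|g^{-1}u(g)\|$, where $g^{-1}$ acts on $V$. This is a function on $\Gamma\backslash G$.

Let $f_0$ be the section that vanishes on $\cF$. For $g\in\cF$ and $a\in G$, write $ga=\beta\bar g$ with $\beta\in\Gamma$ and $\bar g\in\cF$. Then
$$f_0(ga)-f_0(g)=c(\beta),\qquad\operatorname{len}(\beta)\le C\big(1+d(g)+d(a)+d(\bar g)\big),$$
and $g\mapsto\bar g$ preserves the measure on $\cF$. The norm of $c(\beta)$ grows at most exponentially with $\operatorname{len}(\beta)$, and at most linearly if $V$ is trivial. Also $\|g^{-1}\|\le e^{Cd(g)}$ on $V$. Hence
\begin{equation}\label{e:logint}
\log^+[af_0-f_0]\in L^1(\Gamma\backslash G)\qquad\text{for all }a\in G.
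\end{equation}
If $V$ is trivial, then $af_0-f_0\in\Ind\tau$, with norm at most $C(1+d(a))$.

\smallskip
{\sc Step 1.} \emph{For some $i$ there is a section $f$ invariant under $G'=\prod_{j\ne i}G_j$.}

Suppose first that $V$ is trivial, and take $i=1$. Then $G$ acts isometrically on the affine space $f_0+\Ind\tau$. As $G_1$ has no almost invariant vectors, it carries a compactly supported probability measure whose averaging operator on $\Ind\tau$ has norm less than one \cite[\S G.4]{BHV}. The same average is a strict contraction of $f_0+\Ind\tau$, and it commutes with $G'$. Its unique fixed point $f$ is $G'$-invariant.

Suppose now that some $V_i$ is nontrivial, and write $V=V_i\otimes V'$ and $g=(g_i,g')$. Consider the $\xi\in V_i^*$ such that $\xi\circ a=e^{-1}\xi$ for some $a\in G_i$. They span a nonzero invariant subspace, hence all of $V_i^*$. Choose a basis $(\xi_l)$ among them, with corresponding elements $a_l$. Let
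$$\Xi_l(g):\cH\otimes V\to\cH\otimes V'$$
be the contraction with $\xi_l\circ g_i^{-1}$. For fixed $g$, the maps $\Xi_l(g)$ are a complete system of coordinates on $\cH\otimes V$. Since $\Xi_l(g)=e^{-k}\,\Xi_l(ga_l^k)$, any difference $u$ of two sections satisfies
\begin{equation}\label{e:contr}
\|\Xi_l(g)\,u(ga_l^k)\|\le C(g)\,e^{-k}\,[u](ga_l^k),\qquad k\ge0.
\end{equation}
For $u=af_0-f_0$, the Borel--Cantelli lemma and \eqref{e:logint} give $[u](ga_l^k)\le e^{o(k)}$ for almost every $g$. Taking $a=a_l$, we see that the limits in
$$\Xi_l(g)f(g)=\lim_{k\to\infty}\Xi_l(g)\,f_0(ga_l^k)$$
exist almost everywhere. These equations define a map $f$. It is a section, because $f_0$ is one and
$$\Xi_l(\gamma g)(\gamma*v-\gamma*w)=(\tau(\gamma)\otimes\gamma')\,\Xi_l(g)(v-w).$$
Finally, let $y\in G'$. Then $y$ commutes with $a_l$, and $\Xi_l(gy)=\Xi_l(g)$. So \eqref{e:contr} with $u=yf_0-f_0$ shows that $yf=f$.

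\smallskip
{\sc Step 2.} \emph{The section $f$ is also $G_i$-invariant.}

Let $x\in G_i$ and $u=xf-f$. Choose $j\in\{1,2\}$ different from $i$. As $G_j$ commutes with $x$, the map $u$ is $G_j$-invariant. So $w(g)=g^{-1}u(g)$ satisfies
$$w(\gamma g)=\tau(\gamma)w(g),\qquad w(gy)=y^{-1}w(g)\quad\text{for }y\in G_j .$$
If $V_j$ is nontrivial, then $V^*$ is spanned by vectors $\xi$ with $\xi\circ y=e^{-1}\xi$ for some $y\in G_j$. For such $\xi$, the measurable function $\|\xi w\|$ on $\Gamma\backslash G$ is multiplied by $e$ under the measure preserving map $y$. It must vanish, and so $w=0$. If $V_j$ is trivial, then $w/\max(1,\|w\|)$ is a $G_j$-fixed vector of $(\Ind\tau)\otimes V$, and again $w=0$.

Thus $f$ is $G$-invariant.
\end{proof}

\subsection{Estimate of the high frequencies}

\begin{PProp}\label{P:reg}
For every $m\ge1$ there is $C_m$ such that, for all $\lambda\ge1$ and all $h\in E^\perp\otimes\fh$,
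$$\omega(h)\le C_m\Big(\max_{s\in S}\omega(sh-h)+\lambda^{-2m}|h|\Big).$$
\end{PProp}

We fix $m$ and a compact neighborhood $\Omega$ of the identity in $G$. Constants may depend on both.

\subsubsection{Reduction to one weight space}

\begin{lemma}\label{l:ell}
For $g\in\Omega$ and $u\in L^2$,
$$\omega(u)\le C\Big(\sum_\alpha\omega_{\alpha,g}(u)+\lambda^{-2m}|u|\Big).$$
\end{lemma}

\begin{proof}
The operator $Q=1+\sum_\alpha L_{\alpha,g}^m$ is elliptic of order $2m$ and self-adjoint, and $Q\ge1$. Hence $\|v\|_{H^{2m}}\le C|Qv|$, uniformly in $g\in\Omega$. Let $J=(\lambda^{2m}+Q)^{-1}$. The decomposition $u=QJu+\lambda^{2m}Ju$ gives
$$\omega(u)\le C|QJu|\le C|Ju|+C\sum_\alpha|JL_{\alpha,g}^mu|.$$
On $L^2$, the norm of $J$ is at most $\lambda^{-2m}$. The norm of $L_{\alpha,g}^mJ$ is at most $C$, and so is that of its adjoint $JL_{\alpha,g}^m$. For any decomposition $u=u_0+u_1$ we get
$$|JL_{\alpha,g}^mu|\le C|u_0|+\lambda^{-2m}|L_{\alpha,g}^mu_1|.$$
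Taking the infimum proves the lemma.
\end{proof}

\subsubsection{A uniform ergodic theorem}

\begin{lemma}\label{l:erg}
Let $\rho$ be a unitary representation of $G$ in which neither $G_1$ nor $G_2$ has almost invariant vectors. Let $0\ne B\in\fa_1\oplus\fa_2$ and $A_T=\frac1T\int_0^T\rho(\exp tB)\,dt$. Then $\|A_T\Phi\|\to0$ as $T\to\infty$, uniformly over the vectors $\Phi$ whose norm and first derivatives along a fixed basis of the Lie algebra are bounded by one.
\end{lemma}

\begin{proof}
Otherwise there are such vectors $\Phi_j$ and times $T_j\to\infty$ with $\|A_{T_j}\Phi_j\|\ge\varepsilon>0$. For fixed $T$,
$$\|A_{T_j}\Phi_j\|\le\|A_T\Phi_j\|+2T/T_j .$$
The positive definite functions $\langle\rho(\cdot)\Phi_j,\Phi_j\rangle$ are bounded and equicontinuous. A subsequence converges locally uniformly to the coefficient of a cyclic vector $\Phi$, in a representation weakly contained in $\rho$. In that representation $\|A_T\Phi\|\ge\varepsilon$ for all $T$. By the mean ergodic theorem there is a nonzero vector fixed by all $\exp(tB)$, and hence by $G_1$ or by $G_2$. That factor then has almost invariant vectors in $\rho$, a contradiction.
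\end{proof}

\subsubsection{Averaging in the good direction}

Fix two weights $\alpha$ and $\chi$ of $\fh$. Since $\dim(\fa_1\oplus\fa_2)\ge2$, we can choose
$$0\ne B\in\fa_1\oplus\fa_2\qquad\text{with}\qquad\alpha(B)=0,\quad\chi(B)\le0 .$$
Put $b_t=\exp(tB)$. Fix a smooth compactly supported function $\psi\ge0$ on $G$ with integral one. For $T>0$ and $g\in\Omega$ define
$$\mu_g(\gamma)=\frac1T\int_0^T\psi(\gamma^{-1}gb_t)\,dt,\qquad\nu_g=\sum_{\gamma\in\Gamma}\mu_g(\gamma),\qquad P_gu=\sum_{\gamma\in\Gamma}\mu_g(\gamma)\,p_\chi\sigma_G(g)^{-1}(\gamma u).$$
For fixed $T$, the weights $\mu_g$ are bounded and supported in a finite subset of $\Gamma$ that does not depend on $g\in\Omega$.

\begin{lemma}\label{l:aver}
There is a function $\varepsilon(T)\to0$ such that $\int_\Omega|1-\nu_g|\,dg\le\varepsilon(T)$ and
$$\int_\Omega|L_{\alpha,g}^jP_gu|\,dg\le\varepsilon(T)\,\|u\|_{H^{2j}}$$
for $j\in\{0,m\}$ and all $u\in E^\perp\otimes\fh$ of class $H^{2j}$.
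\end{lemma}

\begin{proof}
The function $\sum_\gamma\psi(\gamma^{-1}g)$ on $\Gamma\backslash G$ has integral one, and $\nu_g$ is its Birkhoff average along $b_t$. The first assertion follows from ergodicity.

For the second, let $\tau=\pi|_{E^\perp}\otimes\kappa$, and put
$$\varphi(g)=\psi(g)\,L_{\alpha,g}^j\,p_\chi\sigma_G(g)^{-1}u,\qquad\Phi(g)=\sum_{\gamma\in\Gamma}\tau(\gamma)\varphi(\gamma^{-1}g).$$
The map $\varphi:G\to E^\perp\otimes\fh$ is smooth and has fixed compact support. Its norm and first derivatives are bounded by $C\|u\|_{H^{2j}}$. So $\Phi\in\Ind\tau$, and the same bounds hold for $\Phi$.

For given $\gamma$ and $t$, set $\tilde g=\gamma^{-1}gb_t$, so that $g^{-1}\gamma=b_t\tilde g^{-1}$. By \eqref{e:super} and \eqref{e:L},
$$p_\chi\sigma_G(g)^{-1}\sigma(\gamma)=e^{t\chi(B)}\kappa(\gamma)\,p_\chi\sigma_G(\tilde g)^{-1},\qquad L_{\alpha,g}\,\pi(\gamma)=\pi(\gamma)\,L_{\alpha,\tilde g}.$$
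Therefore
$$L_{\alpha,g}^jP_gu=\frac1T\int_0^Te^{t\chi(B)}\,\Phi(gb_t)\,dt .$$
If $\chi(B)<0$, the right side has norm at most $\|\Phi\|/(T|\chi(B)|)$ in $\Ind\tau$. If $\chi(B)=0$, we apply Lemma \ref{l:erg}, which the gap property allows. In both cases the norm is at most $o(1)\|u\|_{H^{2j}}$ as $T\to\infty$, uniformly in $u$. Since $\Omega$ is compact, this norm controls the integral over $\Omega$.
\end{proof}

\subsubsection{Proof of Proposition \ref{P:reg}}

Put $X=\max_s\omega(sh-h)$. Each element of $\Gamma$ is bounded on $L^2$ and on $H^{2m}$, so $\omega(\gamma h-h)\le C_\gamma X$. Choose $h=h_0+h_1$ with
$$|h_0|+\lambda^{-2m}\|h_1\|_{H^{2m}}\le2\,\omega(h).$$
After projecting, we may assume that $h_0$ and $h_1$ lie in $E^\perp\otimes\fh$.

For $g\in\Omega$, put $v_{\chi,g}=p_\chi\sigma_G(g)^{-1}h$. Lemma \ref{l:ell} gives
\begin{equation}\label{e:red}
\omega(h)\le C\sum_{\alpha,\chi}\omega_{\alpha,g}(v_{\chi,g})+C\lambda^{-2m}|h| .
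\end{equation}
For each pair $(\alpha,\chi)$ we use the corresponding average and the identity
$$v_{\chi,g}=(1-\nu_g)v_{\chi,g}+P_gh_0+P_gh_1-\sum_\gamma\mu_g(\gamma)\,p_\chi\sigma_G(g)^{-1}(\gamma h-h).$$
Since $\omega_{\alpha,g}\le C\omega$ on $\Omega$, it yields
$$\omega_{\alpha,g}(v_{\chi,g})\le C|1-\nu_g|\,\omega(h)+|P_gh_0|+\lambda^{-2m}|L_{\alpha,g}^mP_gh_1|+C_TX .$$
We insert this in \eqref{e:red} and integrate over $\Omega$. There are finitely many pairs $(\alpha,\chi)$, so Lemma \ref{l:aver} gives
$$\omega(h)\le C\varepsilon(T)\,\omega(h)+C_TX+C\lambda^{-2m}|h|,$$
where $C$ does not depend on $T$ and $\varepsilon(T)\to0$. We fix $T$ with $C\varepsilon(T)\le\frac12$. As $\omega(h)\le|h|<\infty$, the proposition follows. \qed

\section{Solution of the linearized problem. Proof of Proposition \ref{P:main}}\label{s:lin}

We first solve the linearized equation in $L^2$, and then truncate the solution.

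\subsection{Approximating a cochain by a coboundary in $L^2$}

The operators $d^0$ and $d^1$ are bounded on $L^2$, and they respect the splitting into $E\otimes\fh$ and $E^\perp\otimes\fh$. On $L^2$ cochains consider the nonnegative operator
$$\Box=d^0(d^0)^*+(d^1)^*d^1 .$$

\begin{lemma}\label{l:box}
The operator $\Box$ has a bounded inverse. On cochains with values in $E\otimes\fh$, the inverse is also bounded in every $H^r$ norm.
\end{lemma}

\begin{proof}
Let $\bar\Gamma$ be a finite quotient through which $\Gamma$ acts on $E$. On the $E$ part, $\Box$ is the image under $\pi$ of a matrix with entries in the group algebra $\C[\bar\Gamma]$. In the regular representation of $\bar\Gamma$, the kernel of this matrix is isomorphic to $H^1(\Gamma,\C[\bar\Gamma]\otimes\fh)$, which vanishes by Lemma \ref{l:super}(2). So the matrix is invertible over $\C[\bar\Gamma]$. Elements of $\Gamma$ are bounded on each $H^r$, and both assertions follow for the $E$ part.

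Suppose that $\Box$ is not invertible on the $E^\perp$ part. Then there are unit cochains $c_j$ with $(d^0)^*c_j\to0$ and $d^1c_j\to0$. Let $\pi'$ be an ultrapower of $\pi|_{E^\perp}$. The sequence $(c_j)$ defines a unit cocycle $c$ for $\pi'\otimes\sigma$ with $(d^0)^*c=0$.

By \eqref{e:super}, the complexification of $\sigma$ is a finite sum of representations $\eta\otimes V$, where $\eta$ is a unitary representation of $\Gamma$ and $V$ is a $G$-module. Each $\pi'\otimes\eta$ is weakly contained in $\pi|_{E^\perp}\otimes\eta$. Induction and restriction preserve weak containment \cite[\S F.3]{BHV}. So neither $G_1$ nor $G_2$ has almost invariant vectors in $\Ind(\pi'\otimes\eta)$. By Proposition \ref{P:van}, $c=d^0u$ for some $u$. Then $\|c\|^2=\langle(d^0)^*c,u\rangle=0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{P:main}}

Let $c$ be a smooth cochain, and put $u=(d^0)^*\Box^{-1}c$. Since $d^1d^0=0$, the operator $(d^1)^*d^1$ commutes with $\Box$. Hence $c-d^0u=\Box^{-1}(d^1)^*d^1c$, and
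\begin{equation}\label{e:L2}
|u|\le C|c|,\qquad|c-d^0u|\le C|d^1c| .
\end{equation}

Let $r=2m$, and take $\lambda=N$ in the definition of $\omega$. Split $u=u'+u''$ and $c=c'+c''$ along $E$ and $E^\perp$. By Lemma \ref{l:box}, $\|u'\|_{H^r}\le C_r\|c\|_r$, so $\omega(u')\le C_rN^{-r}\|c\|_r$. For the other part we write
$$su''-u''=c''_s-(c''-d^0u'')_s .$$
The first term is bounded in $H^r$ by $C_r\|c\|_r$, and the second is bounded in $L^2$ by \eqref{e:L2}. Thus
$$\omega(su''-u'')\le C_r\big(N^{-r}\|c\|_r+|d^1c|\big).$$
Proposition \ref{P:reg} and \eqref{e:tail} now give
\begin{equation}\label{e:final}
|u-S_Nu|\le C_r\,\omega(u)\le C_r\big(N^{-r}\|c\|_r+|d^1c|\big).
\end{equation}

Let $h$ be the real part of $S_Nu$. Estimate \eqref{e:h} follows from \eqref{e:trunc} and \eqref{e:L2}. The cochain $c-d^0h$ is the real part of $(c-d^0u)+d^0(u-S_Nu)$, so \eqref{e:err} follows from \eqref{e:L2} and \eqref{e:final}. This proves Proposition \ref{P:main}. \qed

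\medskip
Finally, suppose that $d^1c=0$. Then $c=d^0u$ by \eqref{e:L2}. By \eqref{e:final}, $|u-S_Nu|$ decays faster than any power of $N$, so $u$ is smooth. Hence $H^1(\Gamma,\mathrm{Vect}^\infty(M))=0$, and the proof of Theorem \ref{t:C} is complete. \qed

\end{document}
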